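# Folding smooth cobordisms into Lagrangian ones: the classification of Lagrangian zigzag concordance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Legendrian knots in ℝ³ admit Lagrangian concordances to a common Legendrian knot if and only if they are smoothly concordant and have the same Thurston–Bennequin and rotation numbers. Neither knot is stabilized. This determines the Lagrangian zigzag concordance relation of Sabloff, Vela-Vick, Wong and Wu, and shows that it has no non-classical invariants. We also compute the relative Lagrangian genus of every pair of Legendrian knots in terms of smooth and classical data. Both results follow from an existence theorem that holds in every contact 3-manifold. As a further application, every knot for which the slice-Bennequin inequality is sharp is concordant to a quasipositive knot.

## 1. Introduction

Links and surfaces are oriented. Lagrangian cobordisms are exact, embedded in the symplectization, and cylindrical at the ends. One is *decomposable* if it is built from Legendrian isotopies, births of standard unknots, and Lagrangian saddles.

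### The problem

Lagrangian concordance is not a symmetric relation. The equivalence relation it generates is called *Lagrangian zigzag concordance* [SVW, SVWW].

More generally, a *zigzag cobordism* between two Legendrian knots is a chain of connected Lagrangian cobordisms between nonempty links, each pointing in either direction. Its genus is the genus of the surface obtained by gluing the chain together. The least such genus is the *relative Lagrangian genus* $g_L(\Lambda_0,\Lambda_1)$. We write $g_4(\Lambda_0,\Lambda_1)$ for the least genus of a connected smooth cobordism.

Sabloff, Vela-Vick, Wong and Wu [SVWW, §1.1] ask how zigzag concordance refines smooth concordance. They also ask whether it still detects symplectic rigidity, in particular through non-classical invariants. We answer both questions.

### Previous results

* Chantraine [Ch] showed that a Lagrangian cobordism $L$ preserves the rotation number $r$ and changes $tb$ by $-\chi(L)$.
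* Lazarev [La] constructed common upper bounds for formally isotopic Legendrians in contact manifolds of dimension at least 5, for a more general notion of cobordism. His proof uses an h-principle that is unavailable in dimension 3.
* Sabloff, Vela-Vick and Wong [SVW] showed that two Legendrian knots in ℝ³ with equal $r$ have Lagrangian cobordisms to a common link, without control of the genus. The bounds $g_L\ge g_4$ and $2g_L\ge|tb(\Lambda_1)-tb(\Lambda_0)|$ appear in [SVW, SVWW].
* In [SVWW], smoothly concordant knots with equal $r$ are joined by a genus-zero chain of possibly *disconnected* Lagrangian cobordisms. That weaker relation does not preserve $tb$.
* Etnyre and Leverson [EL] realized ribbon cobordisms by decomposable ones. Dimitroglou Rizell [DR2] realized totally real concordances by Lagrangian ones. Both results require stabilizing the ends.

### New results

**Theorem A.** For Legendrian knots $\Lambda_0,\dots,\Lambda_m$ in standard ℝ³, the following are equivalent.

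1. There is a Legendrian knot $\Lambda_+$ with a decomposable Lagrangian concordance from each $\Lambda_i$ to $\Lambda_+$.
2. The $\Lambda_i$ are pairwise Lagrangian zigzag concordant.
3. The $\Lambda_i$ are pairwise smoothly concordant and have the same $tb$ and the same $r$.

Thus any invariant that agrees on the two ends of every decomposable concordance is a function of the smooth concordance class, $tb$ and $r$.

For example, there is no Lagrangian concordance in either direction between Chekanov's two $m(5_2)$ knots, because their linearized contact homologies differ [Che, CDGG]. By Theorem A, both are Lagrangian concordant to a single third knot.

**Theorem B.** If Legendrian knots $\Lambda_0,\Lambda_1$ in standard ℝ³ have equal rotation number, then

$$g_L(\Lambda_0,\Lambda_1)=\max\Big\{g_4(\Lambda_0,\Lambda_1),\ \tfrac12\,|tb(\Lambda_1)-tb(\Lambda_0)|\Big\}.$$

This genus is attained by two connected decomposable cobordisms with a common upper end.

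Both theorems follow from a statement that also controls the isotopy class of the surface. To state it, let $(M,\xi)$ be any connected, cooriented contact 3-manifold without boundary. We use the following notation for smooth cobordisms in $[0,1]\times M$.

* $XY$ means $X$ followed by $Y$.
* $\overline X$ is $X$ turned upside down.
* $X\simeq Y$ means that $X$ and $Y$ are smoothly isotopic rel boundary.

A Lagrangian cobordism is regarded as a smooth one by truncating its ends.

Suppose the ends of $X$ are Legendrian. Let $r(X)$ be the Euler number of $\xi|_X$ relative to the oriented tangent vectors of the ends. Let $tb(X)$ be the normal Euler number of $X$ relative to the contact framings. We fix signs so that in ℝ³ each number is the classical invariant of the upper end minus that of the lower end.

**Theorem C (folding theorem).** Let $C$ be a smooth cobordism from a Legendrian link $\Lambda_0$ to a Legendrian link $\Lambda_1$ in $(M,\xi)$, every component of which meets both ends. For a component $F$ of $C$, let $c_i(F)$ be the number of its boundary circles in $\Lambda_i$. The following are equivalent.

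(a) For every $F$ we have $r(F)=0$, and there are integers $k_0(F),k_1(F)$ with

$$k_0+k_1=-\chi(F),\qquad k_0-k_1=tb(F),\qquad k_i\ge c_i(F)-1. \tag{1}$$

(b) There are a Legendrian link $\Lambda_+$ and decomposable Lagrangian cobordisms $L_i$ from $\Lambda_i$ to $\Lambda_+$ such that
$$C\simeq L_0\overline{L_1},$$
and each component of $L_0\overline{L_1}$ consists of exactly one component of $L_0$ and one of $L_1$.

In (b), the component of $L_i$ corresponding to $F$ has Euler characteristic $-k_i(F)$.

The next application concerns the slice-Bennequin inequality $sl\le 2g_4-1$ [Ru]. Problem 1.70 of [K3] asks whether equality forces a knot to be quasipositive. Cornwell, Ng and Sivek [CNS] conjectured that a slice knot with maximal $tb=-1$ bounds a Lagrangian disk. Breen and Zupan [BZ] recently proved both statements for knots bounding star-shaped ribbon disks. We do not settle these two problems, but we prove both statements for all knots up to concordance.

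**Corollary D.**

1. If a knot $K\subset S^3$ has a transverse representative with $sl=2g_4(K)-1$, then there is a ribbon concordance from $K$ to a quasipositive knot.
2. A Legendrian knot $\Lambda\subset\mathbb R^3$ has $tb(\Lambda)=2g_4(\Lambda)-1$ if and only if there is a Lagrangian concordance from $\Lambda$ to a Lagrangian fillable knot. The concordance and the filling can be taken decomposable. If $\Lambda$ is slice, the filling is a disk.

Section 5 gives three more consequences. One is that every knotted 2-sphere in $S^4$ is the union of two Lagrangian disks with the same Legendrian boundary.

### The idea

The key idea of [EL] is that zigzags on the lower end of a ribbon cobordism can be carried upward and spent to make its bands Lagrangian. We cut $C$ into two ribbon cobordisms and apply this idea to both. The task is then to remove the zigzags without adding genus.

As observed in [SVWW], one Lagrangian saddle turns the double stabilization $S_+S_-\Lambda$ into $\Lambda\sqcup U$, where $U$ is the standard unknot. Suppose for illustration that $S_+S_-\Lambda_0=S_+S_-\Lambda_1=J$. Then $J$ carries two surgery arcs $e_0,e_1$, and surgery on $e_i$ gives $\Lambda_i\sqcup U$.

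Slide the feet of the two arcs along $J$ until they *alternate*, and perform both surgeries. The result is a knot. It is obtained from $\Lambda_0$ by the birth of $U$ followed by the saddle $e_1$. It is also obtained from $\Lambda_1$ by a birth followed by the saddle $e_0$. Both cobordisms are annuli.

Attaching two systems of handles to a common lower bound is the method of [La, SVW]. The new point is the alternation, which makes the saddles of each side absorb the unknots of the other.

## 2. Tools

We identify an isotopy of links with its trace. Ambient isotopies are compactly supported and start at the identity. Every Legendrian isotopy extends to an ambient contact isotopy.

We use two elementary rules.

* **(R1)** If $\phi_t$ is an ambient isotopy, then $X\phi\simeq\phi\,\phi_1(X)$. On each side, $\phi$ denotes the trace of the isotopy on the relevant link.
* **(R2)** Cobordisms that are products outside disjoint compact subsets of $M$ commute, up to $\simeq$.

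An isotopy that preserves a link setwise has the product cobordism as its trace.

### 2.1. Births and surgery arcs

A *standard unlink* $O$ is a union of $tb=-1$ unknots in disjoint Darboux balls that miss the rest of the link. Its birth is a Lagrangian cobordism $b(O)$. Legendrian isotopies also induce Lagrangian cobordisms, smoothly isotopic to their traces [Ch, EHK, BST].

In $(\mathbb R^3,\ker(dz-y\,dx))$ consider the two facing cusps with front $z=\pm(|x|-1)^{3/2}$, $|x|\ge1$. Orient them so that the two upper branches point the same way. Join them by the Legendrian arc $\{|x|\le1,\ y=z=0\}$.

A *surgery arc* for a Legendrian link $\Lambda$ is an arc with a neighborhood contactomorphic to a neighborhood of this arc, with $\Lambda$ corresponding to the two cusps. Its endpoints are its *feet*. Surgery replaces the cusps by the two strands $z=\pm f(x)$, where $f>0$ and $f=(|x|-1)^{3/2}$ for $|x|\ge1+\varepsilon$.

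Taking $\varepsilon$ small and $f$ $C^1$-small on $[-1-\varepsilon,1+\varepsilon]$ confines the surgery to any given neighborhood of the arc. We call that neighborhood the *surgery region*. Different choices of $f$ are related by the Legendrian isotopy that interpolates linearly between them.

A *system* $A$ is a finite set of disjoint surgery arcs, and $\Lambda(A)$ is the result of surgery on all of them. There is a decomposable cobordism
$$s(A):\Lambda\to\Lambda(A)$$
that is a product outside the surgery regions. Smoothly, it attaches one band along each arc ([DR1, EHK]; see also [SVW, §2]).

The numbers $tb(X)$ and $r(X)$ are invariant under $\simeq$, additive under composition, and change sign under $X\mapsto\overline X$. The local models give the following values.

| Cobordism | $tb$ | $r$ |
|---|---|---|
| Legendrian isotopy | $0$ | $0$ |
| one birth | $-1$ | $0$ |
| one saddle | $+1$ | $0$ |
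| smooth isotopy inserting one $\pm$ zigzag | $-1$ | $\pm1$ |

In particular, every component of a decomposable cobordism has $tb=-\chi$ and $r=0$.

**Lemma 1.** Let $\Lambda$ be a Legendrian link.

(a) Every isotopy of $\Lambda$ within itself extends to a contact isotopy supported in any given neighborhood of $\Lambda$.

(b) Let $A$ and $E$ be systems on $\Lambda$ with disjoint feet. Then $E$ can be made disjoint from $A$ by a small contact isotopy supported in any given neighborhood of $A\cap E$ in $M\setminus\Lambda$.

*Proof.* (a) Lift the isotopy to the standard neighborhood $J^1\Lambda$ and cut off its contact Hamiltonian.

(b) The set $A\cap E$ is compact and misses $\Lambda$. Finitely many contact vector fields supported in the given neighborhood span $TM$ near this set. By parametric transversality, a generic small composition of their flows makes $E$ transverse to $A$. Transverse curves in a 3-manifold are disjoint. ∎

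### 2.2. Stabilization, keeping track of the isotopy

**Lemma 2.** Let $N=S^1\times\mathbb R^2$, with core $K=S^1\times0$. Consider knots isotopic to $K$ in $N$. Any two isotopies in $N$ between the same two such knots have traces that are isotopic rel boundary in $[0,1]\times N$.

*Proof.* It suffices to show that every loop of oriented, unparametrized knots in $N$ based at $K$ is null-homotopic. Write the loop as $\phi_t(K)$ for an ambient isotopy $\phi_t$. We may prolong $\phi_t$ by any isotopy that preserves $K$.

The map $\phi_1$ is the identity near infinity, so it acts trivially on $H_1(N\setminus K)$ and preserves framings of $K$. We may therefore assume that $\phi_1$ is the identity near $K$. It is then a diffeomorphism of $T^2\times I$ rel boundary.

The mapping class group of $T^2\times I$ rel boundary is $\mathbb Z^2$, generated by twists along the torus [Wa]. Each twist is undone by rotating the inner solid torus, and this rotation preserves $K$. So we may assume $\phi_1=\mathrm{id}$.

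Now the loops $t\mapsto\phi_t(S^1\times\{(u,0)\})$, $u\ge0$, form a free homotopy that starts at the given loop. For large $u$ the loop is constant. ∎

A *stabilization* $\Lambda'$ of a Legendrian link $\Lambda$ is obtained by inserting finitely many zigzags, all within a thin tubular neighborhood $N$ of $\Lambda$. We write $\sigma:\Lambda\to\Lambda'$ for a smooth isotopy inside $N$. By Lemma 2 its trace is well defined. It can be supported in the small balls where the zigzags are inserted.

Two stabilizations with the same numbers of positive and negative zigzags on each component are Legendrian isotopic within $N$. By Lemma 2 this isotopy is compatible with $\sigma$. Hence we may place zigzags wherever we like.

We use the following theorem of Fuchs and Tabachnikov [FT], extended from ℝ³ to arbitrary contact 3-manifolds by Ding and Geiges [DG].

> Two smoothly isotopic oriented Legendrian knots in a contact 3-manifold become Legendrian isotopic after each is stabilized finitely many times.

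**Lemma 3.** Let $h$ be a smooth isotopy between two Legendrian links in a contact 3-manifold. There are stabilizations $\sigma,\sigma'$ of its two ends and a Legendrian isotopy $\theta$ between the stabilized links such that $h\simeq\sigma\,\theta\,\overline{\sigma'}$.

*Proof.* Call $h$ *good* if the conclusion holds. Given such a factorization, we may add zigzags at one end and carry them to the other by a contact isotopy extending $\theta$. By (R1) this gives another such factorization. So, given two composable good isotopies, we can match the numbers of zigzags on the middle link. Hence their composite is good.

Suppose $h$ stays in an open tubular neighborhood $N$ of some link and is isotopic there to the core. Apply the quoted theorem in each component of the contact manifold $N$. By Lemma 2, $h$ is good.

In general, subdivide $h$ into finitely many isotopies, each staying in a tubular neighborhood $N_j$ of one of its own links. At each division point insert a $C^0$-small isotopy to a Legendrian link and back, inside $N_j\cap N_{j+1}$. This writes $h$ as a composite of good isotopies. ∎

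### 2.3. Trading zigzags for unknots

The local move in the next lemma is the one used in [SVWW, §2.2].

**Lemma 4.** Let $\Lambda'\subset N$ be a stabilization of a Legendrian knot $\Lambda$ with $n$ zigzags of each sign. Let $x_1,x_1',\dots,x_n,x_n'$ be any distinct points in this cyclic order on $\Lambda'$. Then there are a system $E\subset N$ on $\Lambda'$, whose $j$-th arc has feet $x_j,x_j'$, and a decomposable cobordism $D:\Lambda\to\Lambda'(E)$ supported in $N$, with the following properties.

(a) $D$ is the disjoint union of an annulus and $n$ disks. Apart from small neighborhoods of the feet, the interval $(x_j,x_j')$ lies on the boundary of the $j$-th disk, and the rest of $\Lambda'$ lies on the annulus.

(b) $D\,\overline{s(E)}\simeq\sigma$.

*Proof.* In a Darboux ball, draw a piece of $\Lambda$ as a horizontal front oriented to the right. Just below it, give birth to a standard unknot, drawn as an eye with its upper strand oriented to the left. After a front isotopy, the horizontal strand and the upper strand of the eye form the pair $z=\pm f(x)$ of §2.1. Undo that surgery, replacing the pair by two facing cusps joined by a surgery arc $e$.

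The resulting front has no crossings. Traversing it, we pass through four cusps in this order:

1. the left foot of $e$, moving down;
2. the left cusp of the eye, moving down;
3. the right cusp of the eye, moving up;
4. the right foot of $e$, moving up.

So the front is $\Lambda$ with one zigzag of each sign. Surgery on $e$ restores $\Lambda\sqcup U$, and the interval between the feet goes to $U$.

The birth and the reversed saddle cancel smoothly. What remains is the isotopy that pushes the strand across the band and the disk of the eye, which is $\sigma$.

Repeat this in $n$ consecutive disjoint balls. Then carry the result to the given $\Lambda'$ by a contact isotopy in $N$, and move the feet to the given points by Lemma 1(a). Append these isotopies to $D$. Property (b) persists by (R1) and Lemma 2. ∎

In the same way, the conclusions of Lemma 4 persist if $E$ is moved by a contact isotopy supported in $N\setminus\Lambda'$.

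## 3. Making the two halves Lagrangian

A *ribbon cobordism* is a cobordism whose height function is Morse with no local maxima. We use the standard normal form for surfaces ([KSS]; see also [EL, §3]). After an isotopy rel boundary, minima come first and maxima last. The saddles are given by disjoint bands, and so can be performed in any order.

**Lemma 5.** Assume condition (a) of Theorem C. Then $C\simeq R_0\overline{R_1}$, where $R_i$ is a ribbon cobordism starting at $\Lambda_i$, and each component $F$ meets $R_i$ in a connected surface of Euler characteristic $-k_i(F)$.

*Proof.* Put $C$ in normal form and fix $F$. Since $F$ is connected, some of its bands form a spanning tree on the set consisting of its lower boundary circles and its minima. Perform these first. The part of $F$ built so far is connected and planar, and has one upper boundary circle. Its Euler characteristic is $1-c_0(F)$.

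The rest of $F$ is connected, because it is attached to this part along a single circle. Turn the rest upside down and repeat the argument. This splits off a connected top part of Euler characteristic $1-c_1(F)$.

Between the two parts there are only saddles. Their number is
$$-\chi(F)-(c_0-1)-(c_1-1)=(k_0-c_0+1)+(k_1-c_1+1).$$
Both summands are nonnegative by (1). Cut after the first $k_0-c_0+1$ of these saddles. Each half is a connected surface with bands attached, so it is connected. Each half also has the required Euler characteristic.

Saddles of different components can be ordered independently, so we can do this for all components at once and cut at a single level. ∎

Let $R$ be a ribbon cobordism starting at a Legendrian link $\Lambda$, every component of which meets $\Lambda$. In each component of $R$, *mark* one component of $\Lambda$. A *model* of $R$ is a factorization
$$R\simeq\sigma\,P\,h,\qquad P=b(O)\,s(A),$$
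in which

* $\sigma:\Lambda\to\Lambda'$ is a stabilization of the marked components only;
* $O$ is a standard unlink whose balls miss the tubular neighborhood used for $\sigma$;
* $A$ is a system on $\Lambda'\cup O$, each arc of which has a foot on a marked component;
* $h$ is a smooth isotopy.

We call $J=(\Lambda'\cup O)(A)$ the *top* of the model.

The next proposition is a version of the realization theorem and the stabilization operation of Etnyre and Leverson [EL]. We include a proof because we need disjoint surgery arcs and control rel boundary.

**Proposition 6.**

(a) $R$ has a model.

(b) Every component of the top $J$ of a model contains an interval of a marked component of $\Lambda'$ lying outside the surgery regions.

By (b) and (R2), any stabilization $\tau$ of $J$ can be made in such intervals. It then satisfies $P\tau\simeq\tau P'$, where $P'$ uses the same unlink and arcs on a further stabilization of the marked components.

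*Proof.* (a) Write $R\simeq b(O)s(B)h$, where for now $b(O)$ denotes smooth births and $s(B)$ denotes smooth band moves. By an ambient isotopy fixing $\Lambda$, shrink the birth disks to standard ones. By (R1) this changes only $B$ and $h$. So we may assume that $O$ is a standard Legendrian unlink.

*Step 1: each band has a foot on a marked component.* Order the bands so that each has a foot on a circle already connected to a marked component by the earlier bands. Suppose the first $j-1$ bands are disjoint and each has a foot on a marked component.

After these are attached, every circle connected to a marked component contains an interval of that component outside the bands. Indeed, such a circle is either the marked component itself or contains a side of a band, and each side has an end on the marked component.

Slide the appropriate foot of the $j$-th band into such an interval, and slide its other foot off the earlier bands. Push its core off the earlier bands through their feet, which are no longer part of the link, and make it thin. These moves are ambient isotopies preserving the link at that level. By (R1) they change only the later bands and $h$. Induction completes this step.

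For each band, call a chosen foot on a marked component its *first* foot.

*Step 2: the bands become surgery arcs.* Let $K$ be the union of the marked components, and let $Z=(\Lambda\cup O)\setminus K$.

All oriented Legendrian arcs are locally contactomorphic. So in a small ball around the second foot of each band, we can choose a short Legendrian segment disjoint from the link, together with a surgery arc joining the link to that segment.

Retract each band along itself into its ball, dragging the first foot and the adjacent part of $K$ along. Continue until the band is the band of the chosen surgery arc and $K$ runs along the chosen segment. Any twisting of the band is transferred to the dragged part of $K$. Then make the rest of $K$ Legendrian by a $C^0$-small isotopy away from the surgery regions.

We obtain an ambient isotopy $\psi$ preserving $Z$, such that $\psi_1(K)$ is Legendrian and $\psi_1(B)$ is the set of bands of a system $A^*$ on $\psi_1(K)\cup Z$.

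*Step 3: the moved link is a stabilization.* Apply Lemma 3 to the isotopy $\psi_t(K)$ in the contact manifold $M\setminus Z$. This gives $\psi\simeq\sigma\theta\overline{\sigma'}$, where $\theta$ is a contact isotopy supported in $M\setminus Z$. Place the zigzags of $\sigma'$ away from the surgery regions of $A^*$, and those of $\sigma$ away from the balls of $O$. Put $A=\theta_1^{-1}(A^*)$. By (R1) and (R2),

$$R\simeq b(O)\,\psi\,s(A^*)\,\overline\psi\,h
\simeq b(O)\,\sigma\theta\overline{\sigma'}\,s(A^*)\,\overline\psi\,h
\simeq\sigma\,b(O)\,s(A)\,\big(\theta\,\overline{\sigma'}\,\overline\psi\,h\big).$$

This is a model.

(b) A component of $J$ that meets no surgery region is the entire top of a component of $P$. That component meets $\Lambda'$, so it is the cylinder over a marked component. Any other component of $J$ contains a strand created by a surgery. One end of that strand continues along a marked component. ∎

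## 4. Proof of Theorem C

**(b) implies (a).** Let $-k_i$ be the Euler characteristic of the component of $L_i$ corresponding to $F$. Then $k_0+k_1=-\chi(F)$. By §2.1, $r(F)=0$ and $tb(F)=k_0-k_1$. That component is connected and has at least $c_i(F)+1$ boundary circles, so $k_i\ge c_i(F)-1$.

**(a) implies (b).** For each component $F$ of $C$, mark one of its boundary circles in $\Lambda_0$ and one in $\Lambda_1$.

### Step 1. A common upper bound for stabilizations

Write $C\simeq R_0\overline{R_1}$ as in Lemma 5, and choose models $R_i\simeq\sigma_iP_ih_i$. Their tops are joined by the smooth isotopy $h_0\overline{h_1}$. Apply Lemma 3 to this isotopy. Then use Proposition 6(b) to move the resulting stabilizations down to the marked components. After renaming, we have

$$C\simeq\sigma_0\,P_0\,\theta\,\overline{P_1}\,\overline{\sigma_1}. \tag{2}$$

Here $\sigma_i:\Lambda_i\to\Lambda_i'$ stabilizes only marked components, and $P_i=b(O_i)s(A_i)$ goes from $\Lambda_i'$ to $J_i$. The contact isotopy $\theta$ satisfies $\theta_1(J_0)=J_1$. The part of $P_i$ corresponding to $F$ is connected and has Euler characteristic $-k_i(F)$.

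For each $F$, choose a component of $J_0$ belonging to $F$, and take its image in $J_1$. By Proposition 6(b), these two circles contain intervals $I_0^F$ and $I_1^F$ of the marked components, outside the surgery regions. By Lemma 1(a), we may prolong $\theta$ by a contact isotopy preserving $J_1$ so that
$$\theta_1(I_0^F)=I_1^F.$$
This does not affect (2).

### Step 2. The two sides have the same numbers of zigzags

Let $p_i$ and $q_i$ be the numbers of positive and negative zigzags that $\sigma_i$ puts on the marked component of $F$. Computing the invariants of $F$ from (2) gives

$$r(F)=(p_0-q_0)-(p_1-q_1),$$
$$tb(F)=-(p_0+q_0)+k_0-k_1+(p_1+q_1).$$

Since $r(F)=0$ and $tb(F)=k_0-k_1$, we get $p_0=p_1$ and $q_0=q_1$.

Inserting a small zigzag in $I_0^F$ and its image under $\theta_1$ in $I_1^F$ preserves (2), by (R1) and (R2). So we may assume
$$p_0=q_0=p_1=q_1=n,$$
where $n$ depends on $F$. We keep the same names for the stabilized links and intervals.

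### Step 3. Two systems with alternating feet

Identify $I_0^F$ with $I_1^F$ by $\theta_1$. Choose $4n$ points on this interval in the order

$$x_1<y_1<x_1'<y_1'<x_2<y_2<x_2'<y_2'<\dots<x_n<y_n<x_n'<y_n'. \tag{3}$$

Apply Lemma 4 to the marked components of $\Lambda_0'$ with feet $x_j,x_j'$, and to those of $\Lambda_1'$ with feet $y_j,y_j'$. We obtain systems $E_i$ on $\Lambda_i'$ and decomposable cobordisms $D_i:\Lambda_i\to\Lambda_i'(E_i)$ with
$$D_i\,\overline{s(E_i)}\simeq\sigma_i.$$
The system $E_i$ misses the balls of $O_i$, and its feet miss the surgery regions of $A_i$.

By Lemma 1(b), move $E_i$ off the arcs $A_i$. Then shrink the surgery regions of $A_i$ so that they miss $E_i$. Shrinking changes $J_i$ by a Legendrian isotopy supported in the old regions, which we absorb into $\theta$. Now $E_i$ is also a system on $J_i$.

Put $E_0^*=\theta_1(E_0)$. The systems $E_0^*$ and $E_1$ on $J_1$ have disjoint feet. By Lemma 1(b), we may prolong $\theta$ by a contact isotopy supported off $J_1$ so that they are disjoint. Equation (2) and the order (3) still hold.

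Finally, choose the surgery regions of $E_0$ and $E_1$ so small that those of $E_i$ miss those of $A_i$, and those of $E_0^*$ miss those of $E_1$.

### Step 4. The two Lagrangian cobordisms

Define
$$Q_i=D_i\,b(O_i)\,s(A_i):\ \Lambda_i\longrightarrow J_i(E_i).$$
This is a decomposable cobordism starting at the *unstabilized* link $\Lambda_i$. By (R2),

$$Q_i\,\overline{s(E_i)}\simeq D_i\,\overline{s(E_i)}\,b(O_i)\,s(A_i)\simeq\sigma_iP_i. \tag{4}$$

Now set

$$\Lambda_+=J_1(E_0^*\cup E_1),\qquad L_0=Q_0\,\theta\,s(E_1),\qquad L_1=Q_1\,s(E_0^*).$$

In $L_0$, the isotopy $\theta$ carries $J_0(E_0)$ to $J_1(E_0^*)$. So $L_0$ and $L_1$ are both decomposable and both end at $\Lambda_+$. Using (R2), (R1), (4) and (2) in turn,

$$
\begin{aligned}
L_0\overline{L_1}
&=Q_0\,\theta\,s(E_1)\,\overline{s(E_0^*)}\;\overline{Q_1}\\
&\simeq Q_0\,\theta\,\overline{s(E_0^*)}\,s(E_1)\,\overline{Q_1}\\
&\simeq Q_0\,\overline{s(E_0)}\;\theta\;s(E_1)\,\overline{Q_1}\\
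&\simeq\sigma_0P_0\,\theta\,\overline{P_1}\,\overline{\sigma_1}\\
&\simeq C.
\end{aligned}
$$

### Step 5. Connectedness

Fix $F$. No foot of $A_0$ lies in $I_0^F$. So by Lemma 4(a), the part of $Q_0$ corresponding to $F$ consists of a connected *main piece* of Euler characteristic $-k_0(F)$, together with $n$ disks. The interval $(x_j,x_j')$ lies on the boundary of the $j$-th disk. The rest of $I_0^F$ lies on the main piece.

By (3), the foot $y_j$ lies in $(x_j,x_j')$, while $y_j'$ lies in none of the intervals $[x_l,x_l']$. Hence the $j$-th saddle of $s(E_1)$ joins the $j$-th disk to the main piece. The part of $L_0$ corresponding to $F$ is therefore connected, with Euler characteristic $-k_0(F)+n-n=-k_0(F)$.

Likewise, $x_j'$ lies in $(y_j,y_j')$, while $x_j$ lies in none of the intervals $[y_l,y_l']$. Hence the $j$-th saddle of $s(E_0^*)$ joins the $j$-th disk of $Q_1$ to its main piece. The part of $L_1$ corresponding to $F$ is connected, with Euler characteristic $-k_1(F)$. ∎

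## 5. Applications

### Proof of Theorem A

Clearly (1) implies (2), and (2) implies (3) by [Ch].

Assume (3), and let $C$ be a smooth concordance from $\Lambda_0$ to $\Lambda_1$. Theorem C applies with $k_0=k_1=0$. Each $L_i$ is connected, has Euler characteristic zero, and has boundary at both ends. So it is an annulus, and $\Lambda_+$ is a knot.

The knot $\Lambda_+$ has the same concordance class, $tb$ and $r$ as all the $\Lambda_i$. Repeat the argument with $\Lambda_+$ and $\Lambda_2$, compose the concordances, and continue by induction. ∎

The same proof works for concordant links whose corresponding components have equal $tb$ and equal $r$.

### Proof of Theorem B

Put $d=\frac12(tb(\Lambda_1)-tb(\Lambda_0))$. This is an integer, because $tb+r$ is odd for every Legendrian knot.

Consider a zigzag cobordism of genus $g'$. It glues to a connected smooth cobordism, so $g'\ge g_4(\Lambda_0,\Lambda_1)$. Each piece has $\chi\le0$ and changes $tb$ by $\pm\chi$, and these Euler characteristics sum to $-2g'$. So $g'\ge|d|$.

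Conversely, let $g=\max\{g_4(\Lambda_0,\Lambda_1),|d|\}$. Adding trivial handles to a minimal cobordism gives a connected cobordism $C$ of genus $g$. The integers $k_0=g+d$ and $k_1=g-d$ are nonnegative and satisfy (1). Theorem C now gives a zigzag cobordism of genus $g$ with two pieces. ∎

### Proof of Corollary D

*Part 2.* Suppose $tb(\Lambda)=2g-1$, where $g=g_4(\Lambda)$. The inequality $tb+|r|\le2g-1$ [Ru] gives $r(\Lambda)=0$. Apply Theorem C to a genus $g$ cobordism from $\Lambda$ to the standard unknot $U$, with $k_0=0$ and $k_1=2g$. Then $L_0$ is a concordance from $\Lambda$ to a knot $\Lambda_+$, and $b(U)L_1$ is a decomposable genus $g$ filling of $\Lambda_+$.

Conversely, a fillable knot satisfies $tb=2g_4-1$ [Ch], and Lagrangian concordance preserves both $tb$ and $g_4$.

*Part 1.* We use two known facts.

* A connected Lagrangian cobordism between Legendrian knots can be perturbed to a symplectic cobordism, cylindrical at the ends, between their positive transverse push-offs ([CGHS]; see also [EL, §5]).
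* If a properly embedded symplectic surface in the standard 4-ball has positively transverse boundary, then that boundary is a quasipositive link [BO].

Let $g=g_4(K)$, and let $\Lambda$ be a Legendrian approximation of the given transverse representative. Negative stabilization does not change the positive transverse push-off. So we may assume $r(\Lambda)=-m\le0$, and then $tb(\Lambda)=2g-1-m$.

The unknot $S_-^mU$ has $r=-m$ and $tb=-1-m$. Apply Theorem C in $S^3$ to a genus $g$ cobordism from $\Lambda$ to $S_-^mU$, with $k_0=0$ and $k_1=2g$. Then $L_0$ is a decomposable, hence ribbon, concordance from $\Lambda$ to a knot $\Lambda_+$.

Perturb $L_1$ to a symplectic cobordism in the symplectization $\mathbb C^2\setminus\{0\}$. Its lower end is the push-off of $S_-^mU$, which is transversely isotopic to a Hopf circle. Contact isotopies of $S^3$ lift to symplectic isotopies of $\mathbb C^2\setminus\{0\}$ that commute with scaling. So we may assume the lower end is a punctured disk in a complex line.

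Add the origin and intersect with a large ball. The result is a symplectic surface whose transverse boundary has the knot type of $\Lambda_+$. By [BO], this knot type is quasipositive. ∎

### Further consequences

**Corollary 7.** The monoid of Lagrangian zigzag concordance classes under connected sum, studied in [SVWW], embeds in $\mathcal C\oplus\mathbb Z^2$, where $\mathcal C$ is the smooth concordance group. In particular, it is cancellative.

*Proof.* The map $\Lambda\mapsto([\Lambda],\,tb(\Lambda)+1,\,r(\Lambda))$ is additive under connected sum. It is injective on zigzag concordance classes by Theorem A. ∎

**Corollary 8.** Two transverse knots in standard $S^3$, taken up to transverse isotopy, admit symplectic concordances to a common transverse knot if and only if they are smoothly concordant and have the same self-linking number.

*Proof.* Symplectic concordance preserves $sl$, by the adjunction formula. For the converse, choose Legendrian approximations and negatively stabilize one of them until their rotation numbers agree. Since $sl=tb-r$, their Thurston–Bennequin numbers then agree too. Apply Theorem A and perturb both concordances to symplectic ones. ∎

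The last consequence is an analogue, for knotted surfaces, of the Akbulut–Matveyev decomposition of a closed 4-manifold into two Stein pieces [AM]. View $S^4$ as the double of the standard symplectic 4-ball.

**Corollary 9.** Every smooth, closed, connected, oriented surface of genus $g$ in $S^4$ is isotopic to the union of two connected decomposable Lagrangian fillings of one Legendrian link in the equator. There is one filling in each hemisphere, and each has Euler characteristic $1-g$. In particular, every 2-knot is the union of two Lagrangian disks.

*Proof.* Isotope the surface so that it meets small balls around the two poles in standard disks. Removing these balls leaves a connected genus $g$ cobordism from $U$ to $U$. Apply Theorem C with $k_0=k_1=g$, and put the two disks back as births. ∎
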